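\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lm}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Not}[Thm]{Notation}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Four bodies with a light messenger]{Super-hyperbolic orbits and noncollision singularities with a light messenger}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give a short proof of the theorem of Huang and Xue that super-hyperbolic orbits and noncollision singularities coexist in the planar four-body problem with masses $(m_1,m_2,1,1)$. Both kinds of solutions are obtained for every $m_1>0$ and all sufficiently small $m_2$. The proof rests on two-body scattering and the Poincar\'e--Miranda theorem. It needs no triple collision blowup, no variational equations and no computer.
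\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we construct, by one elementary argument, two kinds of collision-free solutions of the planar four-body problem. A \emph{noncollision singularity} becomes unbounded in finite time. A \emph{super-hyperbolic orbit} exists for all positive time and satisfies $\max_i|Q_i(t)|/t\to\infty$. The question whether they exist goes back to Painlev\'e in the first case and to Marchal and Saari \cite{MS} in the second. Huang and Xue \cite{HX} showed that both occur for the same four masses. Their orbits are accelerated by near triple collisions. Ours are accelerated by small kicks, whose effect can be computed by hand.

\subsection{The configuration}
Two bodies $Q_3,Q_4$ of mass $1$ form a tight eccentric binary, and a body $Q_1$ of mass $m_1$ recedes from it. A light and fast \emph{messenger} $Q_2$ of mass $m_2=\eps^2$ shuttles between them. At one end of its trip it makes a hairpin turn around $Q_1$. At the other end it makes a hairpin turn around a member of the binary which is moving towards it. In this way it takes energy from the binary and pushes the binary and $Q_1$ apart.

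Each trip changes the elements of the binary by a relative amount $O(\eps)$. We find a cycle of four kicks which, to first order, shrinks the binary and restores its shape. The speeds then grow geometrically, and so does the distance to be covered. If the messenger holds more than half of the kinetic energy released by the binary, the speeds grow faster and we get a singularity. If it holds less than half, the distance grows faster and we get a super-hyperbolic orbit.

\subsection{The statements of the results}

\begin{Thm}\label{ThmMain}
For every $m_1>0$ there is $m_*\in(0,1)$ such that, for $0<m_2<m_*$, the planar four-body problem with masses $(m_1,m_2,1,1)$ has
\begin{enumerate}
\item a collision-free solution on $\R$ with $\frac1t\max_i|Q_i(t)|\to\infty$ as $t\to\infty$;
\item a collision-free solution on an interval $(-\infty,t_\infty)$, $t_\infty<\infty$, with $\max_i|Q_i(t)|\to\infty$ as $t\to t_\infty$.
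\end{enumerate}
\end{Thm}

Taking $\mathcal A=(0,\infty)$, $\lambda_0=1/m_*$ and $\mathcal B_\lambda=(0,1/\lambda)$, we obtain the main theorem of \cite{HX}.

\begin{Thm}[{\cite[Theorem 1.4]{HX}}]\label{ThmHX}
For every $m_1$ in some open neighborhood $\mathcal A$ of $1$, one can find $\lambda_0>1$ and nonempty open sets $\mathcal B_\lambda$, $\lambda\ge\lambda_0$, such that the four-body problem with masses $(m_1,m_2,1,1)$, $m_2\in\mathcal B_\lambda$, has both a collision-free super-hyperbolic orbit and a noncollision singularity.
\end{Thm}

Our sets $\mathcal B_\lambda$ are not those produced by the proof in \cite{HX}. There $m_2$ is close to $m_1(m_1+2)/(2-m_1)$, the messenger is $Q_1$, and the orbits are close to isosceles ones. These features are not part of Theorem \ref{ThmHX}, and we do not recover them. The isosceles problem plays no role here.

\subsection{Backgrounds and implications}
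The arrangement of a binary, a messenger and a distant body comes from the collinear example of Mather and McGehee \cite{MM}, in which Saari and Xia \cite{SX} later found super-hyperbolic motion. These orbits have infinitely many double collisions. Collision-free singularities were constructed by Xia \cite{Xi} for five bodies, by Gerver \cite{G2} for many bodies in the plane, and by Xue \cite{X} for four. Further four-body models are given in \cite{GHX,HX}. The proofs in \cite{X,GHX,HX} establish invariant cones by estimating the derivative of a return map, and the last two also use a numerical check of transversality.

Several of our ideas are borrowed. Light messengers which draw energy from binaries are due to Gerver \cite{G1,G2}. So is a self-similar cycle of encounters with an ellipse perpendicular to the line of flight \cite{G3}. That model has two light bodies, and it underlies \cite{XD,X}. From \cite{XD,X,HX} we take the renormalization, the use of scattering to aim the messenger and of Kepler shear to time its arrival, and the use of angular momentum to exclude a collision with the distant body. Close encounters are modeled by elastic collisions also in \cite{B,KQ}. Lemma \ref{LmReplace} is a form of the method of covering relations, see \cite{ZG}.

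What shortens the proof is the regime in which only one body is light, and is much faster than the others. The messenger then moves on nearly straight lines, the heavy bodies obey an explicit averaged system, and $C^0$ estimates suffice. It also shows that super-hyperbolic orbits do not require a nearly critical mass ratio, as they do in the construction of \cite{HX}.

Section \ref{SPrelim} contains the coordinates, the averaged system and the two classical theorems that we quote. In Section \ref{SProof} we state the properties of the return map and deduce Theorem \ref{ThmMain}. These properties are proved in Section \ref{SReturn}, apart from the absence of collisions, which is proved in Section \ref{SCollision}. Appendix \ref{AppCycle} contains the computation of the cycle of four kicks.

\section{Preliminaries}\label{SPrelim}
We identify the plane with $\mathbb C$ and write $\bar zw=\langle z,w\rangle+i\,z\times w$ and $\hat z=z/|z|$. After rescaling time, we may assume that the gravitational constant is $4$. We call $Q_1,Q_3,Q_4$ the \emph{heavy} bodies.

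\begin{Not}
We fix $m_1>0$ and put $M=\frac{2m_1}{m_1+2}\in(0,2)$ and $m_2=\eps^2$. We also fix $\xi=\frac32$ for part $(1)$ of Theorem \ref{ThmMain} and $\xi=\frac12$ for part $(2)$. The letter $C$ and the symbol $O(\cdot)$ refer to constants depending only on $m_1$ and $\xi$, and $A\asymp A'$ means $C^{-1}A'\le A\le CA'$. The number $\eps$ is chosen last and is sufficiently small.
\end{Not}

\subsection{The coordinates and the renormalization}
Let
$$B=\tfrac12(Q_3+Q_4),\qquad x=\tfrac12(Q_3-Q_4),\qquad R=|Q_1-B|.$$
The members of the binary are $B+\sigma x$, $\sigma=\pm1$. An isolated binary obeys $\ddot x=-x/|x|^3$. Its semimajor axis $a$, angular momentum $G$ and eccentricity vector $\be=e_1+ie_2$ are given by
\begin{equation}\label{EqElements}
\frac1a=\frac2{|x|}-|\dot x|^2,\qquad G=x\times\dot x,\qquad \be=-iG\dot x-\hat x.
\end{equation}
If $a=1$ and $G>0$, then
\begin{equation}\label{EqKepler}
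G=b:=\sqrt{1-|\be|^2},\qquad |x|=\frac{b^2}{1+\langle\be,\hat x\rangle}<2,\qquad \dot x=\frac ib(\be+\hat x).
\end{equation}
We denote by $H$ and $\cL$ the total energy and angular momentum relative to the mass center.

\begin{Def}[Renormalization]
Given a state with $a,G>0$, we apply a Galilean transformation, a rotation and the scaling $(Q,t)\mapsto(Q/a,t/a^{3/2})$ so that $B=\dot B=0$ and $Q_1=\chi:=R/a>0$ at that moment. In this \emph{renormalized frame} we set
$$u=\Re\dot Q_1,\quad V=-\Re\dot Q_2,\quad s=(u,e_1,e_2),\quad\theta=\arg x,\quad \Psi=\frac{2\chi}{V+2u}.$$
The semimajor axis becomes $1$, and $H,\cL$ become $\tilde H=aH$, $\tilde\cL=\cL/\sqrt a$.
\end{Def}

We call $s$ the \emph{shape}. The quantity $\Psi$ will approximate the angle through which the binary has turned during the preceding trip of the messenger.

\subsection{The averaged system}
For a shape $s$ with $u>0$, $Mu^2<2$, $|\be|<1$, an angle $\theta$ and a sign $\sigma$, let $x,\dot x$ be given by \eqref{EqKepler} with $\hat x=\cos\theta+i\sin\theta$. Define
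\begin{gather}
\nu=\sqrt{2-Mu^2},\qquad p=\sigma\Re\dot x=-\sigma\,\frac{e_2+\sin\theta}{b},\qquad \psi=\frac{4u+(3\nu^2-2)p}{\nu},\label{EqPsi}\\
F(s,\theta,\sigma)=\nu\left(\frac2M-up,\ \ \sigma b\Big[i+\frac{(\be+\hat x)\sin\theta}{1+\langle\be,\hat x\rangle}\Big]\right)\in\R\times\mathbb C.\label{EqF}
\end{gather}
We shall see that a trip which starts with a turn around the member $\sigma x$ adds about $\eps F$ to $s$ and about $\eps\psi$ to $\log\Psi$. To time the arrivals of the messenger we shall prescribe the number of revolutions of the binary during each trip. This amounts to prescribing $\psi$, which explains the form of the next proposition. It is proved in Appendix \ref{AppCycle}.

\begin{Prop}\label{PropCycle}
Let $u_*=\sqrt{\xi/M}$. There are $e_*\in(0,1)$, a closed ball $\cN$ of shapes centered at $s_*=(u_*,0,e_*)$ and, for $k\in\Z/4\Z$, signs $\sigma_k$, constants $\psi_k$ and smooth functions $\theta_k:\cN\to\R$ with the following properties.
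\begin{enumerate}
\item At $(s,\theta_k(s),\sigma_k)$, $s\in\cN$, we have $\psi=\psi_k$ and $p>0$, and none of $\partial_\theta\psi$, $\Im x$, $\Im\dot x$ vanishes.
\item At $s=s_*$ the mean of the four values of $p$ is $2u_*/\xi$.
\item For all small $\eta>0$, the vector field $\bar F(s)=\sum_kF(s,\theta_k(s),\sigma_k)$ points strictly inward across the $u$-faces and the $e_1$-faces of the box
$$\cK=\{|u-u_*|\le\eta^2,\ |e_1|\le\eta,\ |e_2-e_*|\le\eta\},$$
and strictly outward across its $e_2$-faces.
\end{enumerate}
\end{Prop}

We fix $\rho>0$ such that $1-|\be|$, $|\Im x|$ and $|\Im\dot x|$ exceed $10\rho$ at all the points in (1).

\subsection{Regularization of double collisions}
The families of orbits through which we search contain collision orbits, although the orbits that we finally select have no collisions. For a heavy body $Q_j$ we write
\begin{equation}\label{EqPair}
z=Q_2-Q_j,\quad\mu=4(m_j+\eps^2),\quad\ddot z=-\frac{\mu z}{|z|^3}+f,\quad h=\frac{|\dot z|^2}2-\frac\mu{|z|},\quad c=z\times\dot z,
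\end{equation}
and we let $P=Q_j+\eps^2z/(m_j+\eps^2)$ be the mass center of the pair.

\begin{Thm}[Levi-Civita \cite{LC}]\label{ThmLC}
As long as the five mutual distances other than $|z|$ are bounded below, solutions continue through the zeros of $z$, and these zeros are isolated. The positions, $h$, $\bar z\dot z$, $\dot P$ and the velocities of the other two bodies are jointly continuous in the time and the initial state. Along each solution $\hat z$ is continuous.
\end{Thm}

Indeed, the substitution $z=w^2$, $dt=|w|^2d\tau$ gives the smooth equations $2w_{\tau\tau}=hw+|w|^2\bar wf$ and $h_\tau=2\langle ww_\tau,f\rangle$, with $2|w_\tau|^2=\mu+h|w|^2$.

\subsection{A topological lemma}
\begin{Def}
Let $D\subset\R^3$ be compact and let $(f_1,f_2,f_3):D\to[-1,1]^3$ be continuous. The sets $\{f_i=1\}$ and $\{f_i=-1\}$ are the \emph{faces} of $f_i$. The triple is \emph{essential} if every continuous map $\Phi:D\to\R^3$ with $\Phi_i=\pm1$ on $\{f_i=\pm1\}$, $i=1,2,3$, has a zero.
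\end{Def}

In particular, an essential triple has a nonempty domain. The Poincar\'e--Miranda theorem \cite{Mi} says that a continuous map $\Phi:[-1,1]^3\to\R^3$ with $\pm\Phi_i(\zeta)\ge0$ for $\zeta_i=\pm1$ has a zero. So the coordinate functions of the cube form an essential triple.

\begin{Lm}\label{LmReplace}
Let $(f_1,f_2,f_3)$ be essential on $D$. Let $g:D\to\R$ be continuous, with $g\ge1$ on one face of $f_1$ and $g\le-1$ on the other. Then $(g,f_2,f_3)$ is essential on $D'=\{|g|\le1\}$. The same holds with $f_2$ or $f_3$ in the role of $f_1$.
\end{Lm}
\begin{proof}
Changing the sign of $f_1$ keeps the triple essential, so we may assume $\pm g\ge1$ on $\{f_1=\pm1\}$. Let $\Phi:D'\to\R^3$ satisfy the face conditions for $(g,f_2,f_3)$. Extend $\Phi_1$ to $D$ by $\pm1$ on $\{\pm g\ge1\}$. For $i=2,3$, extend $\Phi_i$ by $\pm1$ on $\{f_i=\pm1\}$, and then to $D$ by Tietze's theorem. The extended map has a zero. This zero lies in $D'$, since $|\Phi_1|=1$ elsewhere.
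\end{proof}

In this situation we say that we \emph{replace} $f_1$ by $g$. It is understood that $D$ shrinks to $D'$.

\section{The return map and proof of Theorem \ref{ThmMain}}\label{SProof}

\subsection{The return map}
We observe the system just before the messenger reaches the binary.

\begin{Def}\label{DefAdm}
A state is \emph{admissible of type} $k\in\Z/4\Z$ if
\begin{enumerate}
\item[(A1)] in the original units, $R\ge1$, $0<a\le\eps^6$, $G>0$, $|H|\le\eps^{-5}$ and $M/2\le\eps\cL\le2M$;
\item[(A2)] in the renormalized frame, $3\le\Re Q_2\le5$, $V>0$, $|\Im\dot Q_2|\le\eps^{1/2}$, and the \emph{aim} $\alpha=\Im(Q_2-\sigma_kx)/\rho$ lies in $[-1,1]$;
\item[(A3)] $s\in\cN$ and $\theta=\theta_k(s)+\eps^{1/2}\beta$ modulo $2\pi$, where the \emph{phase} $\beta$ lies in $[-1,1]$.
\end{enumerate}
\end{Def}

Condition (A1) gives
\begin{equation}\label{EqSizes}
\chi\ge\eps^{-6},\qquad|\tilde H|\le\eps,\qquad \tfrac12M\eps^{-4}\le\tilde\cL\le2M\eps^2\chi.
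\end{equation}

\begin{Prop}\label{PropReturn}
Let a compact set $D\subset\R^3$ continuously parametrize admissible states of type $k$. Suppose that $(\alpha,\beta,\delta)$ is essential for some function $\delta$. Then there are a compact set $D'\subset D$ and a continuous time $T>0$ on $D'$, measured in the renormalized frame, such that the following holds on $D'$. Primes refer to the state at time $T$, and $\nu,p,\psi,F$ are evaluated at $(s,\theta,\sigma_k)$.
\begin{enumerate}
\item The state at time $T$ satisfies {\rm(A1)} and {\rm(A2)} for type $k+1$, and $(\alpha',\beta,\delta)$ is essential.
\item $s'=s+\eps F+O(\eps^2)$ and $\Psi'/\Psi=1+\eps\psi+O(\eps^2)$.
\item The angle $\theta'$ has a continuous lift $\Theta:D'\to\R$ with $\Theta=\Psi'(1+O(\eps^2))$.
\item $T\asymp\Psi\asymp\eps\chi$, the distance $R$ varies by a factor $1+O(\eps)$ on $[0,T]$, and
$$a/a'=1+2\eps\nu p+O(\eps^2),\qquad R'/R=1+2\eps u/\nu+O(\eps^2).$$
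\item There is no collision on $[0,T]$.
\end{enumerate}
\end{Prop}

The proof occupies Sections \ref{SReturn} and \ref{SCollision}.

\subsection{Proof of Theorem \ref{ThmMain}}
Fix a small $\eta$, independent of $\eps$, such that Proposition \ref{PropCycle}(3) holds and $\cK$ lies in the interior of $\cN$. Put $\delta=(e_2-e_*)/\eta$.

\medskip
{\bf Step 1.} {\it The initial cube.}

For $\zeta\in D_0=[-1,1]^3$, take the state with $a=\eps^6$ and $G>0$ whose renormalized data are
\begin{equation}\label{EqInitial}
\begin{gathered}
\be=i(e_*+\eta\zeta_3),\qquad\theta=\theta_0(s)+\eps^{1/2}\zeta_2,\qquad Q_1=\eps^{-6},\qquad\dot Q_1=u_*+i\eps^2,\\
Q_2=4+i(\sigma_0\Im x+\rho\zeta_1),\qquad\dot Q_2=-\eps^{-1}\sqrt{2-\xi}+i\eps^{1/2}.
\end{gathered}
\end{equation}
Then $R=1$, $\tilde H=\frac\eps2\sqrt{M\xi(2-\xi)}+O(\eps^2)$ and $\tilde\cL=M\eps^{-4}(1+O(\eps^{1/2}))$. So these states are admissible of type $0$. Moreover $(\alpha,\beta,\delta)=\zeta$, and $\Psi$ does not depend on $\zeta$. By Lemma \ref{LmPast} below, their orbits exist without collisions for all $t\le0$.

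We shall construct compact sets $D_0\supset D_1\supset\cdots$ and continuous times $t_n$ on $D_n$, in the original units and with $t_0=0$. We write $s_n,\Psi_n,\alpha_n,\dots$ for the values at time $t_n$, and require the following on $D_n$.
\begin{enumerate}
\item[(I1)] There is no collision on $[0,t_n]$, and the state at $t_n$ is admissible of type $n$ modulo $4$.
\item[(I2)] There is a constant $\Lambda_n$ such that $|\Psi_n/\Lambda_n-1|\le\eps^{7/4}$.
\item[(I3)] For $l=4\lfloor n/4\rfloor$ we have $s_l\in\cK$, and $(\alpha_n,\beta_n,\delta_l)$ is essential.
\end{enumerate}
These hold for $n=0$. Assume that they hold for $n$.

\medskip
{\bf Step 2.} {\it The aim and the phase.}

Apply Proposition \ref{PropReturn} and set $t_{n+1}=t_n+a_n^{3/2}T$. The triple $(\alpha_{n+1},\beta_n,\delta_l)$ is essential on $D'$, and $s_{n+1}=s_l+O(\eps)$ lies in $\cN$. By (I2) and parts (2) and (3) of the proposition,
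$$\Theta=\Lambda_n\big(1+\eps\psi_n+\eps^{3/2}\beta_n\,\partial_\theta\psi+O(\eps^{7/4})\big).$$
Here $\partial_\theta\psi$ is evaluated at $(s_n,\theta_n(s_n),\sigma_n)$, so it has a constant sign and is bounded away from zero. Also $\Lambda_n\asymp\eps\chi_n\ge\eps^{-5}$. Let $\Lambda_{n+1}$ be a multiple of $2\pi$ nearest to $\Lambda_n(1+\eps\psi_n)$. Then
$$g:=\frac{\Theta-\Lambda_{n+1}-\theta_{n+1}(s_{n+1})}{\eps^{1/2}}=\eps\Lambda_n\big(\beta_n\,\partial_\theta\psi+O(\eps^{1/4})\big).$$
On the two faces of $\beta_n$ this function is large and has opposite signs, so we may replace $\beta_n$ by $g$. On the new domain the state at $t_{n+1}$ satisfies (A3) with $\beta_{n+1}=g$. There we also have $\Theta=\Lambda_{n+1}+O(1)$, hence $\Psi_{n+1}/\Lambda_{n+1}=1+O(\eps^2)$. This gives (I1) and (I2) for $n+1$, and it gives (I3) unless $n+1=l+4$.

\medskip
{\bf Step 3.} {\it The shape.}

Suppose $n+1=l+4$. By (A3) and Proposition \ref{PropReturn}(2) for the last four trips,
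$$s_{l+4}=s_l+\eps\bar F(s_l)+O(\eps^{3/2}).$$
Near each face of $\cK$, in a neighborhood independent of $\eps$, the normal component of $\bar F$ is bounded away from zero and has the sign given in Proposition \ref{PropCycle}(3). Since the step has length $O(\eps)$, the shape $s_{l+4}$ still satisfies $|u-u_*|\le\eta^2$ and $|e_1|\le\eta$. For the same reason $\pm\delta_{l+4}>1$ on $\{\delta_l=\pm1\}$. Replacing $\delta_l$ by $\delta_{l+4}$ gives (I3), and the induction is complete.

\medskip
{\bf Step 4.} {\it The time estimate.}

The sets $D_n$ are nonempty, compact and nested. Take the orbit of a point in their intersection. It has no collision before $t_\infty=\lim t_n$. On admissible states $u,\nu,p\asymp1$. So by Proposition \ref{PropReturn}(4) we have $a_n\to0$ and $R_n\to\infty$, and
\begin{equation}\label{EqTimes}
R_{n+1}-R_n\asymp\eps R_n,\qquad t_{n+1}-t_n\asymp\eps R_n\sqrt{a_n},\qquad R(t)\ge\tfrac12R_{n+1}\ \text{ on }[t_n,t_{n+1}].
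\end{equation}
Hence $\max_i|Q_i(t)|\ge R(t)/2\to\infty$ as $t\to t_\infty$.

Each trip multiplies $R\sqrt a$ by $1+\eps(2u-\nu^2p)/\nu+O(\eps^2)$. By Proposition \ref{PropCycle}(2), four consecutive trips multiply it by
$$1+\eps\Big(\frac{16u_*(\xi-1)}{\xi\sqrt{2-\xi}}+O(\eta+\eps^{1/2})\Big),$$
where the implied constant does not depend on $\eta$. For small $\eta$ and $\eps$ the bracket has the sign of $\xi-1$ and is bounded away from zero.

If $\xi=\frac12$, the durations $t_{n+1}-t_n$ decay geometrically. So $t_\infty<\infty$, which proves part (2).

If $\xi=\frac32$, the durations grow geometrically, so $t_\infty=\infty$. By \eqref{EqTimes} we have $(R_{n+1}-R_n)/(t_{n+1}-t_n)\asymp a_n^{-1/2}\to\infty$, and therefore $R_n/t_n\to\infty$. On $[t_n,t_{n+1}]$ we have $R(t)/t\ge R_{n+1}/(2t_{n+1})$, which proves part (1). \qed

\section{Estimate of the return map}\label{SReturn}
In this section and the next we follow the orbit of an admissible state, in the renormalized frame of that state. The symbols $\chi,u,V,\nu,p$ always denote the values at $t=0$. A trip consists of three \emph{flights}, during which the messenger stays away from the heavy bodies, separated by two \emph{flybys}.

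\subsection{The flights}
\begin{Lm}\label{LmStart}
At $t=0$ we have $\dot Q_1=u+O(\eps^2)$ and $\eps V=\nu+O(\eps)$.
\end{Lm}
\begin{proof}
Use the Jacobi vectors $x$, $Q_2-B$ and $Z=Q_1-\frac{2B+\eps^2Q_2}{2+\eps^2}$. Their reduced masses are $2$, $\eps^2+O(\eps^4)$ and $M+O(\eps^2)$. The binary has energy $|\dot x|^2-2/|x|=-1$, and the remaining potential energy is $O(\eps^2)$. So $|\tilde H|\le\eps$ gives
$$\eps^2|\dot Q_2|^2+M|\dot Z|^2=2+O(\eps).$$
In particular $\dot Q_2=O(\eps^{-1})$ and $\dot Z=O(1)$, whence $\tilde\cL=(M+O(\eps^2))\chi\Im\dot Z+O(1)$. By \eqref{EqSizes}, $\Im\dot Z=O(\eps^2)$. Since $\dot Z=\dot Q_1-\frac{\eps^2}{2+\eps^2}\dot Q_2$ and $|\Im\dot Q_2|\le\eps^{1/2}$, the first claim follows. The energy relation now reads $\eps^2V^2+Mu^2=2+O(\eps)$.
\end{proof}

Let $X=(\dot Q_1,\dot B,a,G,\be)$. We call a state on the orbit \emph{tame} if $X=X(0)+O(\eps)$, $R=\chi(1+O(\eps))$ and $|\dot Q_2|\asymp\eps^{-1}$. In a tame state $9\rho\le|x|\le2$, and the heavy bodies have bounded velocities. In the next lemma and in Lemma \ref{LmFlyby}, the constants in the conclusion depend on those in the hypothesis. This is harmless, because a trip has only five pieces and begins with the fixed bounds of Definition \ref{DefAdm}.

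\begin{Lm}\label{LmFlight}
Start from a tame state. As long as the elapsed time $t$ is $O(\eps\chi)$ and $Q_2$ keeps a distance at least $\rho/2$ from the heavy bodies, $\dot Q_2$ varies by $O(\eps)$, $X$ varies by $O(\eps^3)$, and $\arg x$ increases by $(a^{-3/2}+O(\eps^3))t+O(1)$.
\end{Lm}
\begin{proof}
Consider the time up to which $\dot Q_2$ has varied by at most $1$ and $X$ by at most $\eps$. During this time the state is tame. So the component of $Q_2-Q_j$ along the initial direction of $\dot Q_2$ increases at a rate $\asymp\eps^{-1}$, and
$$\int\frac{dt}{|Q_2-Q_j|^2}\le C\eps\int_\R\frac{dy}{\max(\rho/2,|y|)^2}=O(\eps),\qquad\int\frac{dt}{R^2}=O(\eps^3).$$
It follows that $\int|\ddot Q_2|\,dt=O(\eps)$, and that $|\ddot Q_1|$, $|\ddot B|$ and $|\ddot x+x/|x|^3|$ have integrals $O(\eps^3)$. This gives the first two claims and shows that the provisional bounds are never reached. The mean longitude of the binary differs from $\arg x$ by a bounded smooth function of $(x,\dot x)$, and its derivative is $a^{-3/2}+O(|\ddot x+x/|x|^3|)$. This gives the last claim.
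\end{proof}

\begin{Lm}\label{LmPast}
The orbits of the states \eqref{EqInitial} exist without collisions for all $t\le0$.
\end{Lm}
\begin{proof}
Go backward in time as long as $\dot Q_2$ has varied by at most $\eps^{1/2}/4$ and $X$ by at most $\eps^2/4$. Then $\Im(\dot Q_2-\dot Q_1)\ge\eps^{1/2}/2$ and $\Im(\dot Q_1-\dot B)\ge\eps^2/2$. Hence $|Q_2-Q_1|\ge\eps^{3/2}\chi/C$ and $R\ge\eps^2\chi/C$, while $Q_2$ moves away from the binary. Since $\Re(\dot Q_1-\dot B)\asymp1$, we get $\int R^{-2}dt\le C/(\eps^2\chi)=O(\eps^4)$. So the integral bounds of the previous proof hold on the whole interval, and again the provisional bounds are never reached.
\end{proof}

\subsection{The flybys}
We use the notation \eqref{EqPair}.

\begin{Lm}\label{LmFlyby}
Suppose that at time $t_-$ the state is tame, $\rho\le|z|\le2\rho$ and $\langle z,\dot z\rangle<0$. Put $W=|\dot z(t_-)|$.
\begin{enumerate}
\item The distance $|z|$ decreases until a time $t_*$, then increases, and regains its initial value at a time $t_+=t_-+O(\eps)$. The number $c_*=c(t_*)$, the time $t_+$ and the state at $t_+$ depend continuously on the initial state. On $[t_-,t_+]$ the heavy bodies move by $O(\eps)$, and
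\begin{equation}\label{EqInside}
|t-t_*|\le C\eps|z|,\qquad|c-c_*|\le C\eps|z|^2.
\end{equation}
\item The state at $t_+$ is tame, and the velocities of the heavy bodies at $t_+$ and $t_-$ differ by $O(\eps)$. Up to $O(\eps^2)$, $X(t_+)$ is the value of $X$ obtained from the state at $t_-$ by adding the \emph{kick} $-\eps^2(\dot z(t_+)-\dot z(t_-))/m_j$ to $\dot Q_j$.
\item If $|c_*|\le\eps$, then with $\gamma=2\arctan(c_*W/\mu)$ we have
$$\dot z(t_+)=-e^{-i\gamma}\dot z(t_-)+O(\eps),\qquad\dot z(t_+)=W\hat z(t_+)+O(\eps).$$
\end{enumerate}
\end{Lm}
\begin{proof}
(1) Consider the time up to which $|z|\le|z(t_-)|$, $t-t_-\le\eps^{1/2}$ and $|h-h(t_-)|\le h(t_-)/2$. During this time $P$ and the other two heavy bodies have bounded velocities and accelerations, and stay $10\rho$ apart. Thus Theorem \ref{ThmLC} applies, $f=O(1)$ and $h\asymp\eps^{-2}$. We have
$$\frac d{dt}\langle z,\dot z\rangle=\frac12|\dot z|^2+h+\langle z,f\rangle\ge\frac12|\dot z|^2\ge h,\qquad|z||\dot z|=\sqrt{2h|z|^2+2\mu|z|}=O(\eps^{-1}).$$
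Hence $t-t_-=O(\eps)$ and $\int|\dot z|^2dt=O(\eps^{-1})$. By the Cauchy--Schwarz inequality $\int|\dot z|\,dt=O(1)$. Since $\dot h=\langle\dot z,f\rangle$, the energy $h$ varies by $O(1)$. So the interval ends because $|z|$ regains its initial value.

The function $\langle z,\dot z\rangle$ is strictly increasing and $t_*$ is its only zero. Together with Theorem \ref{ThmLC} this gives the continuity statements. Integrating twice from $t_*$ gives $|z|^2\ge(t-t_*)^2/(C\eps^2)$. The second bound in \eqref{EqInside} follows from $|\dot c|=|z\times f|\le C|z|$ and the monotonicity of $|z|$ on each side of $t_*$. Finally $Q_j=P+O(\eps^2)$, so all the heavy bodies move by $O(\eps)$.

(2) Since $h$ varies by $O(1)$, we have $|\dot z(t_+)|=W+O(\eps)$. So $\dot Q_j=\dot P-\eps^2\dot z/m_j+O(\eps^3)=\dot P+O(\eps)$ at $t_\pm$, which gives the claim on the velocities. Let $\tilde X$ be $X$ computed with $P$ in place of $Q_j$. Up to $O(\eps^2)$, the accelerations of $P$ and the other two heavy bodies are those due to the attraction within the binary alone. Therefore $\tilde X$ varies by $O(\eps^3)$. At $t_\pm$ Taylor's formula gives
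$$X=\tilde X-\frac{\eps^2}{m_j}\,\frac{\partial X}{\partial\dot Q_j}\,\dot z+O(\eps^2),$$
and the two values of $\partial X/\partial\dot Q_j$ differ by $O(\eps)$. Subtracting gives the formula for $X(t_+)$, and tameness follows.

(3) Consider the Runge--Lenz type vector $A=\mu\hat z+ic_*\dot z$, in which the angular momentum is frozen at the value $c_*$. It is continuous even if a collision occurs, since then $c_*=0$. By \eqref{EqInside},
$$\dot A=i\mu\hat z\,\frac{c-c_*}{|z|^2}+ic_*f=O(\eps),$$
so $A(t_+)=A(t_-)+O(\eps^2)$. At $t_\pm$ we have $c=O(\eps)$, hence $\dot z(t_\pm)=\pm W\hat z(t_\pm)+O(\eps)$. Multiplying the relation for $A$ by $W$, we obtain
$$(\mu+ic_*W)\,\dot z(t_+)=-(\mu-ic_*W)\,\dot z(t_-)+O(\eps).\qedhere$$
\end{proof}

\subsection{Proof of Proposition \ref{PropReturn}(1)--(4)}
We replace the first function of the essential triple four times, and leave $\beta$ and $\delta$ unchanged. Each flight ends at a transversal crossing, so all the functions below are continuous in the parameter.

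\medskip
{\bf Step 1.} {\it The turn around a member of the binary.}

Let $Q_j$ be the member $B+\sigma_kx$, and $z=Q_2-Q_j$. Initially $1\le\Re z\le7$, $\Im z=\rho\alpha$ and $\dot z=-V+O(1)$. The heights of the two members differ by at least $20\rho$. By Lemma \ref{LmFlight}, after a time $O(\eps)$ we reach $\Re z=\rho$, and all heights have changed by $O(\eps)$. This ends the first flight. Now Lemma \ref{LmFlyby} applies and gives $c_*=\rho V\alpha+O(1)$. So we may replace $\alpha$ by $c_*/\eps^{3/2}$.

On the new domain $\gamma=O(\eps^{1/2})$, and $\pm\gamma\asymp\eps^{1/2}$ on the new faces. By Lemma \ref{LmFlyby}(3), the second flight starts with
$$\dot Q_2=Ve^{-i\gamma}+O(1),\qquad\hat z=1+O(\eps^{1/2}).$$
The messenger thus moves to the right, away from $Q_j$. While $\Re(Q_2-B)\le4$, its height differs from that of $Q_j$ by $O(\eps^{1/2})$, so it clears the other member. By Lemma \ref{LmFlight}, it reaches $\Re(Q_1-Q_2)=\rho$ after a time $T_1\asymp\eps\chi$, and at that moment
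$$\Im(Q_2-Q_1)=-\chi\,(\tan\gamma+O(\eps)).$$
So we may replace $c_*/\eps^{3/2}$ by $\tilde\alpha=\Im(Q_2-Q_1)/\rho$.

\medskip
{\bf Step 2.} {\it The turn around $Q_1$.}

Apply Lemma \ref{LmFlyby} with $j=1$, and denote the resulting quantities by $\tilde c_*$ and $\tilde\gamma$. We have $\tilde c_*=-\rho V\tilde\alpha+O(1)$, and we replace $\tilde\alpha$ by $\tilde c_*/\eps^{3/2}$. The third flight starts to the left of $Q_1$ with $\dot Q_2=-Ve^{-i\tilde\gamma}+O(1)$. It reaches $\Re(Q_2-B)=4$ after a time $T_2\asymp\eps\chi$. We define $T$ to be this moment, so that $T=T_1+T_2+O(\eps)$.

On the flights $\dot Q_1=u+O(\eps)$ and $\dot B=O(\eps)$. Therefore
\begin{equation}\label{EqAxis}
Q_1-B=\chi+ut+O(\eps^2\chi)\qquad\text{on }[0,T].
\end{equation}
In particular, the renormalization at time $T$ involves a rotation by only $O(\eps^2)$. At time $T$ we have
$$\Im(Q_2-B)=\chi\,(\tan\tilde\gamma+O(\eps)),\qquad\rho\alpha'=(1+O(\eps))\Im(Q_2-B)+O(1).$$
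So we may replace $\tilde c_*/\eps^{3/2}$ by $\alpha'$. Let $D'$ be the resulting domain. On it $Q_2-B=O(1)$ at time $T$. From now on we consider only orbits from $D'$.

\medskip
{\bf Step 3.} {\it The velocities and the new shape.}

At both ends of the second flight $\Im(Q_2-Q_1)=O(1)$. At both ends of the third flight $\Im(Q_2-B)=O(\eps^2\chi)$, by \eqref{EqAxis}. So $\Im\dot Q_2$ has mean $O(\eps)$ on each of these flights, and by Lemma \ref{LmFlight} it is $O(\eps)$ throughout them.

It follows that $\Im\dot z=O(1)$ at both ends of each flyby. As $|\dot z|\asymp\eps^{-1}$ is conserved up to $O(\eps)$, each flyby reverses $\Re\dot z$ up to $O(\eps)$. The two targets have horizontal velocities $p+O(\eps)$ and $u+O(\eps)$. Hence
\begin{equation}\label{EqSpeeds}
\dot Q_2=\begin{cases}V+2p+O(\eps)&\text{on the second flight},\\-(V+2p-2u)+O(\eps)&\text{on the third flight}.\end{cases}
\end{equation}
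By Lemmas \ref{LmStart} and \ref{LmFlyby}(2), the two kicks are $-2\eps\nu$ and $2\eps\nu/m_1$, up to $O(\eps^2)$. The first adds $-\eps\nu$ to $\dot B$ and $-\sigma_k\eps\nu$ to $\dot x$. By \eqref{EqElements}, the changes over the whole trip are, up to $O(\eps^2)$,
$$\Delta(\dot Q_1-\dot B)=\frac{2\eps\nu}M,\qquad\Delta\frac1a=2\eps\nu p,\qquad\Delta\be=i\sigma_k\eps\nu\,(G-\dot x\Im x),$$
with the right sides evaluated at $t=0$. The next renormalization rotates by $O(\eps^2)$ and multiplies velocities by $\sqrt{a'}=1-\eps\nu p+O(\eps^2)$. Using \eqref{EqKepler} and \eqref{EqF}, we obtain $s'=s+\eps F+O(\eps^2)$. By \eqref{EqSpeeds}, in the new frame $\Re Q_2=4+O(\eps)$, $\Im\dot Q_2=O(\eps)$ and
\begin{equation}\label{EqNewV}
V'+2u'=\sqrt{a'}\,(V+2p+O(\eps)).
\end{equation}
This proves (A2).

\medskip
{\bf Step 4.} {\it The return time.}

By \eqref{EqAxis} and \eqref{EqSpeeds},
$$T_1=\frac{\chi+O(1)}{V+2p-u+O(\eps)},\qquad T_2=\frac{\chi+uT_1+O(\eps^2\chi)}{V+2p-2u+O(\eps)}.$$
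Consequently
$$T=\frac{2\chi}V\Big(1+\frac{2(u-p)}V+O(\eps^2)\Big),\qquad R'=\chi\Big(1+\frac{2u}V+O(\eps^2)\Big).$$
Since $1/V=\eps/\nu+O(\eps^2)$, part (4) is proved. Thus $a$ decreases and $R$ increases, while $G$ stays positive and $H,\cL$ are conserved. This proves (A1) and completes part (1).

Next, \eqref{EqNewV} gives $\Psi'=(a')^{-3/2}T(1+O(\eps^2))$. Dividing by $\Psi=2\chi/(V+2u)$, we get
$$\frac{\Psi'}\Psi=1+3\eps\nu p+\frac{\eps(4u-2p)}\nu+O(\eps^2)=1+\eps\psi+O(\eps^2),$$
which completes part (2).

Finally, continue $\arg x$ along the orbit from its initial value $\theta_k(s)+\eps^{1/2}\beta$, and at time $T$ subtract the small angle $\arg(Q_1-B)$. This defines a continuous lift $\Theta$ of $\theta'$. The first flight and the flybys contribute $O(\eps)$, and on the other two flights $a=a'+O(\eps^2)$. So Lemma \ref{LmFlight} gives $\Theta=(a')^{-3/2}T(1+O(\eps^2))+O(1)$. As $T\ge\eps^{-5}/C$, part (3) follows. \qed

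\section{Excluding double collisions}\label{SCollision}
We now prove Proposition \ref{PropReturn}(5). By the previous section, a collision on an orbit from $D'$ can occur only at the time $t_*$ of one of the two flybys, and then $c_*=0$.

\subsection{The messenger and the binary}
By (A2), Lemma \ref{LmFlight} and \eqref{EqSpeeds}, at both ends of the first flyby we have
$$\Im\dot z=-\sigma_k\Im\dot x(0)+O(\eps^{1/2}).$$
If $c_*=0$, then Lemma \ref{LmFlyby}(3) gives $\dot z(t_+)=-\dot z(t_-)+O(\eps)$. Hence $\Im\dot x(0)=O(\eps^{1/2})$, which contradicts $|\Im\dot x(0)|\ge10\rho$.

\subsection{The messenger and the distant body}
After a collision with $Q_1$ the messenger would return along the ray on which it came. We show that the angular momentum $\cL$ has meanwhile carried the binary away from this ray.

Use \eqref{EqPair} with $j=1$ and suppose $z(t_*)=0$. Let $I=[T_0,T]$, where $T_0$ is the start of the second flight. Put
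$$Y=B-P,\qquad\varphi=\arg(Y/z),\qquad d=\min(|Q_2-Q_3|,|Q_2-Q_4|).$$
On $I$ we have $|Y|\asymp|z|+d\asymp\chi$, and $\varphi$ is continuous by Theorem \ref{ThmLC}. At both ends of $I$ we have $Q_2-B=O(1)$, so that $Y=\frac{m_1}{m_1+\eps^2}z+O(1)$ and
\begin{equation}\label{EqEnds}
\varphi=O(1/\chi)\pmod{2\pi}\qquad\text{at }T_0\text{ and at }T.
\end{equation}
Choose the branch with $\varphi(T_0)=O(1/\chi)$, and let $\kappa=\max_I|\varphi|+1/\chi$.

We first bound the rotation of $z$. Only the binary exerts a torque, so
$$\dot c=4\sum_{i=3,4}z\times(Q_i-Q_1)\,\big(|Q_i-Q_2|^{-3}-|Q_i-Q_1|^{-3}\big).$$
Since $z\times(Q_i-Q_1)=z\times(Y\pm x)$, we get $|\dot c|\le C\kappa\chi|z|\,d^{-3}$.

By \eqref{EqSpeeds} we have $d\asymp1+(t-T_0)/\eps$ for $t\le t_*$ and $d\asymp1+(T-t)/\eps$ for $t\ge t_*$. On the two flights we also have $|z|\asymp1+|t-t_*|/\eps$. Together with Lemma \ref{LmFlyby}(1), this shows that for $t\in I$ and $\tau$ between $t_*$ and $t$,
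$$|z(\tau)|\le C|z(t)|,\qquad|t-t_*|\le C\eps|z(t)|,\qquad d(\tau)\ge C^{-1}\big(d(t)+|t-\tau|/\eps\big).$$
Integrating from $c(t_*)=0$, we obtain at every time in $I$
$$|c|\le C\kappa\chi|z|\cdot\eps\,d^{-3}\min(|z|,d)\le C\kappa\eps|z|^2d^{-2},$$
because $\chi\le C\max(|z|,d)$. Since $\int_Id^{-2}dt=O(\eps)$, it follows that
\begin{equation}\label{EqTurn}
\int_I\frac{|c|}{|z|^2}\,dt\le C\kappa\eps^2.
\end{equation}

We next compute the rotation of $Y$. In the Jacobi vectors $x,z,Y$ we have $\tilde\cL=2G+M_1c+M_2\,Y\times\dot Y$, with reduced masses $M_1\le\eps^2$ and $M_2\asymp1$. Thus
$$\dot\varphi=\frac{Y\times\dot Y}{|Y|^2}-\frac c{|z|^2}=\frac{\tilde\cL-2G}{M_2|Y|^2}+O\Big(\frac{|c|}{|z|^2}\Big).$$
By \eqref{EqSizes}, the first term on the right is positive, and its integral $\Omega\asymp\eps\tilde\cL/\chi$ over $I$ satisfies
$$C^{-1}\eps^{-3}/\chi\le\Omega\le C\eps^3.$$
Now \eqref{EqTurn} gives $\kappa\le\Omega+C/\chi+C\kappa\eps^2$, so $\kappa\le2\Omega$. Therefore $\varphi(T)-\varphi(T_0)=\Omega(1+O(\eps^2))$. This is much larger than $1/\chi$ and much smaller than $1$, which contradicts \eqref{EqEnds}. The proof of Proposition \ref{PropReturn} is complete. \qed

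\appendix
\section{The cycle of four kicks}\label{AppCycle}
Here we prove Proposition \ref{PropCycle}.

\medskip
{\bf Step 1.} {\it The four angles.}

Since $2u_*/\xi=2/\sqrt{M\xi}>1$, we can choose $e_*\in(0,1)$ such that
$$\frac{\sqrt{8+e_*^2}}{4b_*}=\frac{2u_*}\xi,\qquad b_*=\sqrt{1-e_*^2}.$$
The polynomial $2S^2+e_*S-1$ is positive at $\pm1$ and negative at $-e_*$ and at $0$. So its roots satisfy $-1<S_-<-e_*<0<S_+<1$. Moreover,
$$\Delta:=S_+-S_-=\tfrac12\sqrt{8+e_*^2},\qquad(1+e_*S_+)(1+e_*S_-)=b_*^2.$$
Let $\theta_k(s_*)$ be the four angles whose sine is $S_+$ or $S_-$, in any order, and let $\sigma_k$ be minus the sign of the sine. The corresponding values of $p$ are $|e_*+S_\pm|/b_*>0$. Their mean is $\Delta/(2b_*)=2u_*/\xi$, which is (2). Let $\psi_k$ be the corresponding values of $\psi$.

At $u_*$ we have $3\nu^2-2=4-3\xi\ne0$. So by \eqref{EqPsi} the equation $\psi=\psi_k$ determines $p=p_k(u)$ as a smooth function of $u$ alone. Since $\cos\theta_k(s_*)\ne0$, we can define $\theta_k(s)$ near $s_*$ by
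\begin{equation}\label{EqSine}
S_k:=\sin\theta_k(s)=-e_2-\sigma_kb\,p_k(u).
\end{equation}
At $s_*$ the quantities $\partial_\theta\psi$ and $\Im\dot x$ are nonzero multiples of $\cos\theta_k$, and $\Im x$ is a nonzero multiple of $S_k$. So (1) holds on a small ball $\cN$.

\medskip
{\bf Step 2.} {\it The $u$-component of $\bar F$.}

This component is $4\nu\,(2/M-u\bar p(u))$, where $\bar p$ is the mean of the $p_k$. It vanishes at $u_*$, because $Mu_*\bar p(u_*)=2$. If $\bar\psi$ is the mean of the $\psi_k$, then $\bar\psi\nu=4u+(4-3Mu^2)\bar p$. We differentiate at $u_*$, using $d\nu/du=-Mu/\nu$, and get
$$-\frac{8-2\xi}{2-\xi}=-8+(4-3\xi)\frac{d\bar p}{du},\qquad\text{that is,}\qquad\frac{d\bar p}{du}=\frac2{2-\xi}>0.$$
So $u\bar p(u)$ is strictly increasing near $u_*$, and $\bar F$ points inward across the $u$-faces of $\cK$.

\medskip
{\bf Step 3.} {\it The $\be$-component of $\bar F$.}

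Since $\sum_k\sigma_k=0$, this component is $\nu bE$, where
$$E=\sum_k\sigma_kS_k\,\frac{e_1+\cos\theta_k+i(e_2+S_k)}{1+e_1\cos\theta_k+e_2S_k}.$$
The indices form two pairs, each with the same $\sigma_k$ and $S_k$ and with opposite $\cos\theta_k$. By \eqref{EqSine}, $S_k$ is even in $e_1$. Hence $\Re E$ is odd and $\Im E$ is even in $e_1$. For $e_1=0$ we have
$$\Im E=-\sum_k\sigma_kq_k,\qquad q_k=\frac{1-S_k^2}{1+e_2S_k}.$$
At $s_*$ every $q_k$ equals $\frac12$, by the choice of $S_\pm$. So $E(s_*)=0$.

At $s_*$ we also have $\sum_k|S_k|=2\Delta$ and $\sum_k|S_k|/(1+e_*S_k)=2\Delta/b_*^2$. Equation \eqref{EqSine} gives $\partial_{e_2}S_k=-(1+e_*S_k)/b_*^2$. Therefore
\begin{align*}
\partial_{e_1}\Re E&=\sum_k\frac{\sigma_kS_k(1-q_k)}{1+e_*S_k}=-\frac\Delta{b_*^2},\\
\partial_{e_2}\Im E&=-\sum_k\sigma_k\Big(\frac{2S_k+e_*/2}{b_*^2}-\frac{S_k}{2(1+e_*S_k)}\Big)=\frac{3\Delta}{b_*^2}.
\end{align*}
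The other two derivatives in $e_1,e_2$ vanish by parity. On $\cK$ we have $|u-u_*|\le\eta^2$, so
$$E=\frac\Delta{b_*^2}\big(-e_1+3i(e_2-e_*)\big)+O(\eta^2).$$
For small $\eta$ this points inward across the $e_1$-faces and outward across the $e_2$-faces, which proves (3). \qed

\begin{thebibliography}{GHX}
\bibitem[B]{B} S. Bolotin, \emph{Degenerate billiards in celestial mechanics}, arXiv:1612.08907.
\bibitem[G1]{G1} J. Gerver, \emph{A possible model for a singularity without collisions in the five body problem}, J. Differential Equations 52 (1984), 76--90.
\bibitem[G2]{G2} J. Gerver, \emph{The existence of pseudocollisions in the plane}, J. Differential Equations 89 (1991), 1--68.
\bibitem[G3]{G3} J. Gerver, \emph{Noncollision singularities: do four bodies suffice?}, Experiment. Math. 12 (2003), 187--198.
\bibitem[GHX]{GHX} J. Gerver, G. Huang, J. Xue, \emph{A new mechanism for noncollision singularities}, arXiv:2202.08534.
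\bibitem[HX]{HX} G. Huang, J. Xue, \emph{Super-hyperbolic orbits and noncollision singularities in a four-body problem}, arXiv:2302.12410.
\bibitem[KQ]{KQ} A. Knauf, M. Quaschner, \emph{Nondeterministic particle systems}, arXiv:2411.04038.
\bibitem[LC]{LC} T. Levi-Civita, \emph{Sur la r\'egularisation du probl\`eme des trois corps}, Acta Math. 42 (1920), 99--144.
\bibitem[MS]{MS} C. Marchal, D. Saari, \emph{On the final evolution of the $n$-body problem}, J. Differential Equations 20 (1976), 150--186.
\bibitem[MM]{MM} J. Mather, R. McGehee, \emph{Solutions of the collinear four body problem which become unbounded in finite time}, Lecture Notes in Phys. 38 (1975), 573--597.
\bibitem[Mi]{Mi} C. Miranda, \emph{Un'osservazione su un teorema di Brouwer}, Boll. Un. Mat. Ital. (2) 3 (1940), 5--7.
\bibitem[SX]{SX} D. Saari, Z. Xia, \emph{The existence of oscillatory and superhyperbolic motion in Newtonian systems}, J. Differential Equations 82 (1989), 342--355.
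\bibitem[Xi]{Xi} Z. Xia, \emph{The existence of noncollision singularities in Newtonian systems}, Ann. of Math. 135 (1992), 411--468.
\bibitem[X]{X} J. Xue, \emph{Non-collision singularities in a planar 4-body problem}, Acta Math. 224 (2020), 253--388.
\bibitem[XD]{XD} J. Xue, D. Dolgopyat, \emph{Non-collision singularities in the planar two-center-two-body problem}, Comm. Math. Phys. 345 (2016), 797--879.
\bibitem[ZG]{ZG} P. Zgliczy\'nski, M. Gidea, \emph{Covering relations for multidimensional dynamical systems}, J. Differential Equations 202 (2004), 32--58.
\end{thebibliography}
\end{document}
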